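\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}

\begin{document}

\begin{center}
\textbf{\Large A subquadratic exponent in Khovanskii's theorem\\[2mm]
for arbitrary Pfaffian chains}

\vspace{3mm}
{\large Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}
This paper concerns the number of nondegenerate solutions of a system of Pfaffian equations as a function of the length $s$ of the underlying chain. Khovanskii's classical bound contains the factor $2^{s(s-1)/2}$, and it has been an open question whether an exponent of order $s^2$ is necessary. We prove that it is not. For every Pfaffian chain, in any number of variables, the factor can be replaced by $\exp(Cs^2\log\log s/\log s)$ with an absolute constant $C$. No integrability is required of the Pfaffian system away from the solution under study. The proof keeps Khovanskii's reduction to iterated Jacobians and shows that the resulting polynomial system has far fewer isolated solutions than its B\'ezout number. As a consequence, a sigmoid network with $W$ parameters and $U$ units has VC dimension $o(W^2U^2)$, which improves the order of the bound of Karpinski and Macintyre. Whether a singly exponential bound holds remains open.
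\end{abstract}

\section{Introduction}

Pfaffian functions are solutions of triangular systems of first-order differential equations with polynomial coefficients. They include exponential polynomials, Gaussian mixture densities and the functions computed by sigmoid networks. Much of their quantitative theory derives from one result, Khovanskii's analogue of B\'ezout's theorem \cite{Kh80,Kh91}. Estimates for the topology of Pfaffian sets \cite{GV} and for the VC dimension of neural networks \cite{KM} inherit from it a factor that is exponential in the square of the length of the chain.

This factor has long been regarded as too large. Bickerton et al.\ \cite{BH} recently examined the sharpness of Khovanskii's bound one parameter at a time. They showed that exponential growth in the chain length does occur, and recorded the belief that the quadratic exponent can be improved, perhaps to a linear one. There is local evidence for this belief, since Gabrielov and Khovanskii \cite{GK} bounded the multiplicity of a single isolated solution by a much smaller quantity. The published refinements of the global count concern special chains and retain a factor of the same type. For polynomial systems with $n+k+1$ monomials, Bihan and Sottile \cite{BS} reduced it to $2^{k(k-1)/2}$. Wang and Wang \cite{WW} lowered the constant in that bound by resolving the first Jacobian hypersurface. For general chains we know of no bound with a subquadratic exponent; see \cite{LN} for a recent self-contained account of the classical theorem.

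\paragraph{Setting}
A \emph{Pfaffian chain} of length $s\ge1$ and degree $\alpha\ge1$ on $\R^n$ is a sequence of smooth functions $f_1,\dots,f_s$ such that
\[
\frac{\partial f_j}{\partial x_i}(x)=P_{ji}\bigl(x,f_1(x),\dots,f_j(x)\bigr),\qquad 1\le i\le n,\quad 1\le j\le s,
\]
where the $P_{ji}$ are real polynomials of degree at most $\alpha$. Given real polynomials $F_1,\dots,F_n$ of degrees at most $\beta_1,\dots,\beta_n$, where each $\beta_i\ge1$, consider the system
\begin{equation}\label{eq:system}
F_i\bigl(x,f_1(x),\dots,f_s(x)\bigr)=0,\qquad i=1,\dots,n.
\end{equation}
A solution is \emph{nondegenerate} if the Jacobian matrix of the system is invertible there. Khovanskii's theorem, in the form given in \cite{GV}, bounds the number of such solutions by
\begin{equation}\label{eq:classical}
2^{s(s-1)/2}\,\beta_1\cdots\beta_n\,\bigl(\min(n,s)\,\alpha+\beta_1+\dots+\beta_n-n+1\bigr)^s .
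\end{equation}

\paragraph{A subquadratic exponent}
For $s\ge3$ put
\[
\kappa(s)=\frac{s^2\log\log s}{\log s}.
\]
We show that the number of nondegenerate solutions of \eqref{eq:system} is at most
\begin{equation}\label{eq:new}
e^{C\kappa(s)}\,\beta_1\cdots\beta_n\,(\alpha+\beta_1+\dots+\beta_n)^s ,
\end{equation}
where $C$ is an absolute constant. Thus the exponent in \eqref{eq:classical} has the wrong order of magnitude, which confirms the first part of the belief recorded in \cite{BH}. We do not reach the linear exponent suggested there. Table~\ref{tab:summary} lists the bound together with two consequences.

\begin{table}[h]
\centering\small
\begin{tabular}{|p{6.4cm}|p{3.5cm}|p{3.2cm}|}
\hline
Quantity & Earlier bound & This paper\\ \hline\hline
Nondegenerate solutions, chain of length $s$ & factor $2^{s(s-1)/2}$ \cite{Kh91} & factor $e^{C\kappa(s)}$\\ \hline
VC dimension, $W$ parameters and $U$ sigmoid units & $O(W^2U^2)$ \cite{KM} & $O(\kappa(WU))$\\ \hline
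Nondegenerate critical points of a mixture of $k$ Gaussians, uniformly in the dimension & factor $2^{(k-1)(k-2)/2}$ \cite{Ng} & factor $e^{C\kappa(k)}$\\ \hline
\end{tabular}
\caption{Comparison with earlier bounds. In the first and last rows only the factor with the largest exponent in $s$ or $k$ is displayed.}
\label{tab:summary}
\end{table}

\paragraph{Key proof ideas}
The topological half of the proof is Khovanskii's. By Rolle's theorem, the $s$ transcendental relations are replaced one at a time by Jacobian determinants. The degrees of these determinants may double at each step, and their product is the source of $2^{s(s-1)/2}$.

Our contribution is the count of solutions of the final polynomial system. After a normalization, the derivatives of each Jacobian along suitable vector fields are universal Laurent polynomials in the derivatives of the preceding one. These Laurent polynomials are homogeneous for a large family of gradings, and the gradings reveal that only a short list of low-order derivatives forces the degrees to double. We promote these derivatives to new unknowns of small weight. Each new unknown has a bounded cost in the weighted B\'ezout theorem, and in return the degrees grow by a factor close to one per step. Trading degree for additional unknowns is an old device, familiar from Strassen's degree bound \cite{St}. What matters here is the choice of the unknowns and their weights.

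A general Pfaffian system is integrable only along the given solution, whereas Rolle's theorem moves the points being counted off that solution. Our vector fields therefore need not commute. For this reason derivatives are indexed by words throughout, and no two derivatives are ever interchanged.

\paragraph{Implications}
Since $C$ does not depend on $n$, the bound \eqref{eq:new} remains effective when the number of variables grows with the chain. This is the situation in learning theory, where the variables are the parameters of a network. The gain is asymptotic and is not meant for numerical use with short chains.

\paragraph{Paper organization}
Section~\ref{sec:prelim} recalls the two classical tools that we need. Section~\ref{sec:main} states the bounds for iterated Jacobians and for Pfaffian systems, and Section~\ref{sec:consequences} states the consequences. The two theorems are proved in Section~\ref{sec:proofs}. The Appendix contains the remaining proofs, including those of the classical tools.

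\paragraph{Notation}
Logarithms are natural, and $C$ denotes an absolute constant whose value may vary. For a tuple $F=(F_1,\dots,F_r)$ we write $dF=dF_1\wedge\dots\wedge dF_r$, and $dz$ is the standard volume form in the coordinates $z$. A polynomial $1$-form has degree at most $\alpha$ if all its coefficients do. When each variable $X_j$ is given a weight $\omega_j>0$, the \emph{weighted degree} of a polynomial is the largest value of $\sum_j\nu_j\omega_j$ over its monomials $\prod_jX_j^{\nu_j}$.

\section{Preliminaries}\label{sec:prelim}

It is convenient to work with a version of Khovanskii's Pfaffian manifolds, which include the graphs of chains.

\begin{definition}\label{def:manifold}
Let $\eta_1,\dots,\eta_s$ be polynomial $1$-forms of degree at most $\alpha$ on $\R^{n+s}$. A set $M_0$ is a \textbf{Pfaffian manifold} of codimension $s$ and degree $\alpha$, defined by these forms, if there are submanifolds
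\[
M_0\subset M_1\subset\dots\subset M_s=\R^{n+s}
\]
and smooth functions $h_l:M_l\to\R$, $1\le l\le s$, with the following properties. We have $M_{l-1}=\{h_l=0\}$, and at every point of $M_{l-1}$ the restriction of $\eta_l$ to the tangent space of $M_l$ is nonzero and is a positive multiple of $dh_l$.
\end{definition}

Each $M_l$ is closed and has dimension $n+l$. At its points the forms $\eta_{l+1},\dots,\eta_s$ are linearly independent, and their common kernel is the tangent space of $M_l$.

\begin{example}[Graph of a chain]\label{ex:graph}
Use coordinates $(x,y)\in\R^n\times\R^s$ and let $M_l=\{y_j=f_j(x)\text{ for all }j\le s-l\}$. For $j=s+1-l$ take
\[
h_l=y_j-f_j(x),\qquad \eta_l=dy_j-\sum_iP_{ji}(x,y_1,\dots,y_j)\,dx_i .
\]
Then the graph $M_0$ of the chain is a Pfaffian manifold of codimension $s$ and degree $\alpha$.
\end{example}

\begin{example}[A function with a restricted domain]
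The graph of $y=\log x$ over $(0,\infty)$ is a Pfaffian manifold, with $h_1=x-e^y$ and $\eta_1=dx-x\,dy$.
\end{example}

Let $F=(F_1,\dots,F_r)$ be polynomials and $\eta_1,\dots,\eta_s$ polynomial $1$-forms in $r+s$ variables $z$. Their \emph{iterated Jacobians} are the polynomials $J_1,\dots,J_{s+1}$ defined recursively by
\begin{equation}\label{eq:J}
J_l\,dz=dF\wedge dJ_1\wedge\dots\wedge dJ_{l-1}\wedge\eta_l\wedge\dots\wedge\eta_s .
\end{equation}
In particular, $J_{s+1}$ is the Jacobian determinant of the square system
\begin{equation}\label{eq:final}
F(z)=b,\qquad J_1(z)=c_1,\ \dots,\ J_s(z)=c_s .
\end{equation}
The next statement is a compact form of the reduction in \cite{Kh80,Kh91}.

\begin{proposition}[Khovanskii--Rolle reduction]\label{prop:rolle}
Let $M_0\subset\R^{n+s}$ be a Pfaffian manifold defined by $\eta_1,\dots,\eta_s$. Suppose that the restrictions to $M_0$ of real polynomials $F_1,\dots,F_n$ have at least $m$ nondegenerate common zeros. Adjoin one more coordinate, let $F_{n+1}(z)=\|z\|^2$ on $\R^{n+1+s}$, and form the iterated Jacobians of $F=(F_1,\dots,F_{n+1})$ and $\eta_1,\dots,\eta_s$. Then there are $b\in\R^{n+1}$ and nonzero real numbers $c_1,\dots,c_s$ for which \eqref{eq:final} has at least $2m$ nondegenerate real solutions.
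\end{proposition}

The second tool is also standard.

\begin{lemma}[Weighted B\'ezout inequality]\label{lem:bezout}
Give $N$ variables positive rational weights $\omega_1,\dots,\omega_N$, and let $e_1,\dots,e_N$ be positive rational numbers. Any $N$ polynomials of weighted degrees at most $e_1,\dots,e_N$ have at most $\prod_ie_i/\prod_j\omega_j$ isolated common zeros in $\C^N$.
\end{lemma}

\section{General bounds}\label{sec:main}

\subsection{Iterated Jacobians}

Our first theorem is purely algebraic. It places no condition on the forms other than a bound on their degrees.

\begin{theorem}[\textbf{Iterated Jacobians}]\label{thm:jacobians}
Let $F_1,\dots,F_r$ be polynomials on $\C^{r+s}$ of degrees at most $\beta_1,\dots,\beta_r$, where each $\beta_i\ge1$. Let $\eta_1,\dots,\eta_s$ be polynomial $1$-forms of degree at most $\alpha$, where $\alpha\ge1$, and put $K=\sum_i(\beta_i-1)+s\alpha$. Let $b\in\C^r$ and let $c_1,\dots,c_s$ be nonzero. Then, for every integer $L\ge2$, the number of isolated solutions of \eqref{eq:final} in $\C^{r+s}$ is at most
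\[
\beta_1\cdots\beta_r\,(3K)^s\exp\Bigl(\frac{s^2}{L}+2sL^{2L}\log L\Bigr).
\]
\end{theorem}

For comparison, \eqref{eq:J} gives $\deg J_l\le2^{l-1}K$, and the ordinary B\'ezout theorem then gives $\beta_1\cdots\beta_r\,K^s\,2^{s(s-1)/2}$.

\subsection{Pfaffian systems}

Combining Theorem~\ref{thm:jacobians} with Proposition~\ref{prop:rolle} yields the main result.

\begin{theorem}[\textbf{Pfaffian B\'ezout bound}]\label{thm:main}
Let $M_0\subset\R^{n+s}$ be a Pfaffian manifold of codimension $s$ and degree $\alpha$, where $n,s,\alpha\ge1$. Let $F_1,\dots,F_n$ be real polynomials of degrees at most $\beta_1,\dots,\beta_n$, where each $\beta_i\ge1$. Denote by $Z$ the number of nondegenerate common zeros of their restrictions to $M_0$.
\begin{itemize}
\item[(a)] With $K=1+\sum_i(\beta_i-1)+s\alpha$, for every integer $L\ge2$,
\[
Z\le\beta_1\cdots\beta_n\,(3K)^s\exp\Bigl(\frac{s^2}{L}+2sL^{2L}\log L\Bigr).
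\]
\item[(b)] There is an absolute constant $C$ such that, for $s\ge3$,
\[
Z\le e^{C\kappa(s)}\,\beta_1\cdots\beta_n\,(\alpha+\beta_1+\dots+\beta_n)^s .
\]
\end{itemize}
In particular, both bounds apply to the nondegenerate solutions of \eqref{eq:system}.
\end{theorem}

Some comments on the statement are in order.
\begin{itemize}
\item[(i)] For fixed $s$, the dependence on $\alpha$ and the $\beta_i$ has the same order as in \eqref{eq:classical}.
\item[(ii)] A fixed value of $L$ in part (a) already replaces $2^{s(s-1)/2}$ by $e^{s^2/L+O_L(s)}$. Part (b) comes from letting $L$ grow slowly with $s$.
\item[(iii)] The constants have not been optimized. With $L=3$, the factor in part (a) drops below $2^{s(s-1)/2}$ only when $s$ is of order $10^5$.
\end{itemize}

\section{Sign patterns, VC dimension and mixtures}\label{sec:consequences}

A \emph{Pfaffian function of format} $(U,\alpha,\beta)$ is a polynomial of degree at most $\beta$ in the coordinates and in the members of a chain of length $U$ and degree $\alpha$. The passage from a B\'ezout bound to a count of sign patterns goes back to Warren \cite{Wa} for polynomials and to Karpinski and Macintyre \cite{KM} for Pfaffian functions.

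\begin{corollary}[Sign patterns]\label{cor:signs}
Let $g_1,\dots,g_m$ be Pfaffian functions of format $(U,\alpha,\beta)$ on $\R^W$, each with its own chain, where $WU\ge3$. As $\theta$ ranges over $\R^W$, the vector $(\mathbf 1\{g_j(\theta)>0\})_{j\le m}$ takes at most
\[
(2m+1)^W\,\bigl(3W(\alpha+\beta)\bigr)^{3WU}\,e^{C\kappa(WU)}
\]
values.
\end{corollary}

Consider next a feedforward network of any depth with $U$ units. Each unit applies $\sigma(t)=1/(1+e^{-t})$ to an affine combination of the inputs and of the outputs of earlier units. The network reports whether one further affine combination of the inputs and unit outputs is positive. Every coefficient is either a fixed number or one of $W$ real parameters. The VC dimension is the largest size of a set of inputs on which all binary labelings can be realized by varying the parameters.

\begin{corollary}[Sigmoid networks]\label{cor:vc}
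If $WU\ge3$, the VC dimension of the network is at most
\[
C\,W^2U^2\,\frac{\log\log(WU)}{\log(WU)} .
\]
\end{corollary}

The bound of \cite{KM} is $O(W^2U^2)$, which is $O(W^4)$ when $U\le W$. Corollary~\ref{cor:vc} shows that this order is not attained. A large gap remains, since the examples of Koiran and Sontag \cite{KS} give a lower bound of order $W^2$.

Finally, Am\'endola, Engstr\"om and Haase \cite{AEH} used \eqref{eq:classical} to bound the number of nondegenerate critical points of a Gaussian mixture, and Nguyen \cite{Ng} refined their estimate. Both bounds have an exponent quadratic in the number of components.

\begin{corollary}[Gaussian mixtures]\label{cor:mixtures}
A real linear combination of $k\ge3$ Gaussian densities on $\R^d$, with arbitrary means and positive definite covariance matrices, has at most $2^d(2d+2)^k e^{C\kappa(k)}$ nondegenerate critical points.
\end{corollary}

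\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Counting the solutions of the Jacobian system}

\paragraph{PROOF OF THEOREM~\ref{thm:jacobians}.}
We may assume that \eqref{eq:final} has a solution, so that none of $J_1,\dots,J_s$ is the zero polynomial. For $1\le l\le s$ let
\[
O_l=\{z\in\C^{r+s}:J_1(z)\cdots J_l(z)\ne0\}.
\]
Steps 1 and 2 derive a homogeneous recursion for the derivatives of the Jacobians. Steps 3 to 5 use it to build an equivalent system with additional unknowns. Step 6 counts the solutions of that system.

\paragraph{Step 1. Normalized Jacobians.}
By \eqref{eq:J}, the forms
\begin{equation}\label{eq:coframe}
dF_1,\dots,dF_r,\quad dJ_1,\dots,dJ_{l-1},\quad \eta_l,\dots,\eta_s
\end{equation}
are a basis of the cotangent space at each point of $O_l$. For $l\le j\le s$, let $E^l_j$ be the member of the dual basis that corresponds to $\eta_j$. It is a rational vector field, regular on $O_l$. It annihilates $F_1,\dots,F_r,J_1,\dots,J_{l-1}$, and for $i\ge l$ the value $\eta_i(E^l_j)$ is $1$ if $i=j$ and $0$ otherwise.

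The coefficient of $\eta_l$ in the expansion of $dJ_l$ in the basis \eqref{eq:coframe} is $E^l_lJ_l$. Hence
\begin{equation}\label{eq:Jrec}
J_{l+1}=J_l\cdot E^l_lJ_l .
\end{equation}
Define rational functions $G_1,\dots,G_s$ by
\[
G_1=J_1,\qquad G_{l+1}=E^l_lG_l .
\]
By induction $G_{l+1}$ is regular on $O_l$. We claim that
\begin{equation}\label{eq:monomial}
J_l=G_l\,\mu_l(G_1,\dots,G_{l-1}),
\end{equation}
where the monomials $\mu_l$ are given by $\mu_1=1$ and $\mu_{l+1}=G_l\mu_l^2$. Suppose that this holds up to index $l$. Then for each $i\le l$, the function $G_i$ is a Laurent monomial in $J_1,\dots,J_i$. So $E^l_l$ annihilates $G_1,\dots,G_{l-1}$, and \eqref{eq:Jrec} gives $J_{l+1}=(G_l\mu_l)(G_{l+1}\mu_l)$. This proves the claim.

Define nonzero numbers $\gamma_1,\dots,\gamma_s$ recursively by $c_l=\gamma_l\,\mu_l(\gamma_1,\dots,\gamma_{l-1})$. Let $(\mathrm H_l)$ denote the condition
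\[
J_1(z)=c_1,\ \dots,\ J_l(z)=c_l .
\]
By \eqref{eq:monomial}, if $z$ satisfies $(\mathrm H_l)$ and $l<s$, then $z\in O_l$ and
\begin{equation}\label{eq:next}
z\text{ satisfies }(\mathrm H_{l+1})\quad\Longleftrightarrow\quad G_{l+1}(z)=\gamma_{l+1}.
\end{equation}

The vector fields of consecutive levels are related by
\begin{equation}\label{eq:Erec}
E^{l+1}_j=E^l_j-\frac{E^l_jG_l}{E^l_lG_l}\,E^l_l,\qquad l<j\le s .
\end{equation}
Indeed, the right-hand side annihilates $F_1,\dots,F_r$ and $G_1,\dots,G_l$, and therefore $J_1,\dots,J_l$. It also gives the required values to $\eta_{l+1},\dots,\eta_s$, because these forms vanish on $E^l_l$.

\paragraph{Step 2. A homogeneous recursion.}
A \emph{word of level} $l$ is a nonempty finite sequence $w=(j_1,\dots,j_p)$ with letters in $\{l,\dots,s\}$. Put
\[
u_{l,w}=E^l_{j_1}E^l_{j_2}\cdots E^l_{j_p}G_l .
\]
This function is regular on $O_l$. For $l<s$ and the one-letter word $(l)$ we have $u_{l,(l)}=G_{l+1}$.

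Fix $l<s$. Let $\mathcal R_l$ be the polynomial ring over $\C$ with one indeterminate $Y_w$ for each word of level $l$, with $Y_{(l)}$ inverted. For $l\le j\le s$, let $\delta_j$ be the derivation of $\mathcal R_l$ given by $\delta_jY_w=Y_{jw}$, where $jw$ is $w$ with the letter $j$ placed in front. For $j>l$ put
\[
\delta'_j=\delta_j-\frac{Y_{(j)}}{Y_{(l)}}\,\delta_l .
\]
For a word $w=(j_1,\dots,j_p)$ of level $l+1$ define
\[
Q_{l,w}=\delta'_{j_1}\cdots\delta'_{j_p}Y_{(l)}\in\mathcal R_l .
\]
For instance, $Q_{l,(j)}=Y_{(j,l)}-Y_{(j)}Y_{(l,l)}/Y_{(l)}$.

The substitution $Y_v\mapsto u_{l,v}$ carries $\delta_j$ to $E^l_j$. By \eqref{eq:Erec} it carries $\delta'_j$ to $E^{l+1}_j$. Consequently
\begin{equation}\label{eq:urec}
u_{l+1,w}=Q_{l,w}\bigl((u_{l,v})_v\bigr)\qquad\text{on }O_{l+1}.
\end{equation}

Now let $a_l,\dots,a_s$ be arbitrary real numbers, and write $a(w)=a_{j_1}+\dots+a_{j_p}$. Grade $\mathcal R_l$ by
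\begin{equation}\label{eq:grading}
\deg Y_v=a(v)-a_l .
\end{equation}
Then $Y_{(l)}$ has degree $0$, and $\delta_j$ raises degrees by $a_j$. The derivation $(Y_{(j)}/Y_{(l)})\delta_l$ raises them by $(a_j-a_l)+a_l=a_j$ as well. It follows that
\begin{equation}\label{eq:homog}
Q_{l,w}\text{ is homogeneous of degree }a(w)\text{ for the grading \eqref{eq:grading}.}
\end{equation}

\paragraph{Step 3. Light and heavy words.}
Put $\lambda=1+1/L$ and $A=3K$. For $l\ge0$ and a word $w=(j_1,\dots,j_p)$ let
\[
a^l_j=A\lambda^{l+j},\qquad a^l(w)=a^l_{j_1}+\dots+a^l_{j_p}.
\]
If $w$ has level $l$, define its \emph{size} to be $|w|_l=\sum_i\lambda^{j_i-l}$. Then
\begin{equation}\label{eq:twodegrees}
a^{l-1}(w)=A\lambda^{2l}\,\frac{|w|_l}{\lambda},\qquad a^l(w)-a^l_l=A\lambda^{2l}\,(|w|_l-1).
\end{equation}
The first quantity is the degree that the recursion will deliver for $u_{l,w}$. The second is the degree needed to apply \eqref{eq:homog} once more.

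Call a word $w\ne(l)$ of level $l$ \emph{heavy} if $|w|_l\ge L+1$, and \emph{light} otherwise. Since $\lambda/(\lambda-1)=L+1$, equation \eqref{eq:twodegrees} gives
\begin{equation}\label{eq:heavy}
a^{l-1}(w)\le a^l(w)-a^l_l\qquad\text{if $w$ is heavy.}
\end{equation}
Every word $w\neq(l)$ has size at least $\lambda$. The function $t\mapsto t/(\lambda(t-1))$ decreases from $L$ to $1$ on $[\lambda,L+1]$. Hence
\begin{equation}\label{eq:light}
a^l(w)-a^l_l>0\quad\text{and}\quad 1<\frac{a^{l-1}(w)}{a^l(w)-a^l_l}\le L\qquad\text{if $w$ is light.}
\end{equation}

A light word has at most $L$ letters. Each of its letters $j$ satisfies $1+(j-l)/L\le\lambda^{j-l}<L+1$, so $0\le j-l<L^2$. The number of light words of any given level is therefore at most
\begin{equation}\label{eq:count}
\sum_{p=1}^{L}L^{2p}\le2L^{2L}.
\end{equation}
This bound does not depend on $r$ or $s$.

\paragraph{Step 4. The enlarged system.}
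Give each coordinate of $z$ weight $1$. For $1\le l\le s-1$ and each light word $w$ of level $l$, introduce a new unknown $X_{l,w}$ of weight $a^l(w)-a^l_l$. By induction on $l\le s-1$ we define, for every word $w$ of level $l$, a polynomial $T_{l,w}$ in $z$ and the new unknowns of levels below $l$, such that
\begin{equation}\label{eq:Tdegree}
T_{l,w}\text{ has weighted degree at most }a^{l-1}(w).
\end{equation}

Consider $l=1$. We have $\deg J_1\le K$. By Cramer's rule $E^1_j=J_1^{-1}B_j$, where $B_j$ is a vector field with polynomial coefficients of degree at most $K$. For any polynomial $q$,
\[
E^1_j\bigl(q\,J_1^{-2p}\bigr)=\bigl(J_1\,B_jq-2p\,q\,B_jJ_1\bigr)\,J_1^{-2p-2}.
\]
Starting from $G_1=J_1$, we find that a word $w$ with $p$ letters has $u_{1,w}=q_w/J_1^{2p}$, where $q_w$ is a polynomial with
\[
\deg q_w\le(2p+1)K\le pA\le a^0(w).
\]
Set $T_{1,w}=q_w/c_1^{2p}$. This satisfies \eqref{eq:Tdegree}.

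Suppose that level $l\le s-2$ has been treated. For a word $w$ of level $l+1$, let $T_{l+1,w}$ be the result of the following substitution in $Q_{l,w}$:
\[
Y_{(l)}\mapsto\gamma_{l+1},\qquad
Y_v\mapsto X_{l,v}\ \ (v\text{ light}),\qquad
Y_v\mapsto T_{l,v}\ \ (v\text{ heavy}).
\]
The result is a polynomial, since only $Y_{(l)}$ can occur with a negative exponent. Each $Y_v$ with $v\ne(l)$ has been replaced by a polynomial of weighted degree at most $a^l(v)-a^l_l$. For light $v$ this is the definition of the weight. For heavy $v$ it follows from \eqref{eq:Tdegree} and \eqref{eq:heavy}. Applying \eqref{eq:homog} with $a=a^l$ shows that $T_{l+1,w}$ has weighted degree at most $a^l(w)$. This is \eqref{eq:Tdegree} for level $l+1$.

The enlarged system is
\begin{align}
&F(z)=b,\qquad J_1(z)=c_1, \label{eq:E1}\\
&T_{l,(l)}=\gamma_{l+1} &&(1\le l\le s-1), \label{eq:E2}\\
&X_{l,w}=T_{l,w} &&(1\le l\le s-1,\ w\text{ light of level }l). \label{eq:E3}
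\end{align}
There are $r+s$ equations in \eqref{eq:E1} and \eqref{eq:E2} together, and one equation in \eqref{eq:E3} for each new unknown. So the system is square.

\paragraph{Step 5. Equivalence of the two systems.}
The right-hand side of \eqref{eq:E3} involves only $z$ and unknowns of lower level. These equations therefore say that $X=X(z)$ for a polynomial map $X(\cdot)$. We claim that, for $l\le s-1$,
\begin{equation}\label{eq:agree}
\text{if $z$ satisfies $(\mathrm H_l)$, then }T_{l,w}(z,X(z))=u_{l,w}(z)\text{ for all words $w$ of level $l$.}
\end{equation}
For $l=1$ this is the definition of $T_{1,w}$. Suppose that it holds for some $l\le s-2$, and let $z$ satisfy $(\mathrm H_{l+1})$. By \eqref{eq:next} we have $\gamma_{l+1}=u_{l,(l)}(z)$. By \eqref{eq:E3} and the induction hypothesis, every other polynomial substituted for a $Y_v$ in Step 4 takes the value $u_{l,v}(z)$ at $(z,X(z))$. Now \eqref{eq:urec} gives \eqref{eq:agree} for $l+1$.

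In particular, when $(\mathrm H_l)$ and \eqref{eq:E3} hold, the $l$th equation of \eqref{eq:E2} reads $G_{l+1}(z)=\gamma_{l+1}$. By \eqref{eq:next} it is equivalent to $(\mathrm H_{l+1})$. Since \eqref{eq:E1} contains $(\mathrm H_1)$, induction on $l$ shows that the solution set of \eqref{eq:E1}--\eqref{eq:E3} is exactly the graph of $X(\cdot)$ over the solution set of \eqref{eq:final}. The two systems thus have the same number of isolated solutions.

\paragraph{Step 6. The count.}
All weights are positive and rational, so Lemma~\ref{lem:bezout} applies. The equations \eqref{eq:E1} have weighted degrees at most $\beta_1,\dots,\beta_r$ and $A$. By \eqref{eq:Tdegree}, the $l$th equation of \eqref{eq:E2} has weighted degree at most $a^{l-1}_l=A\lambda^{2l-1}$.

By \eqref{eq:Tdegree} and \eqref{eq:light}, the equation for $X_{l,w}$ in \eqref{eq:E3} has weighted degree at most $a^{l-1}(w)$, which is at most $L$ times the weight of $X_{l,w}$. By \eqref{eq:count} there are at most $2sL^{2L}$ such equations. The number of isolated solutions is therefore at most
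\[
\beta_1\cdots\beta_r\cdot A\prod_{l=1}^{s-1}\bigl(A\lambda^{2l-1}\bigr)\cdot L^{2sL^{2L}}
=\beta_1\cdots\beta_r\,(3K)^s\,\lambda^{(s-1)^2}\,L^{2sL^{2L}} .
\]
Since $\lambda\le e^{1/L}$, the theorem follows. \qed

\subsection{The bound for Pfaffian systems}

\paragraph{PROOF OF THEOREM~\ref{thm:main}.}
(a) Let $m\le Z$ be an integer. Proposition~\ref{prop:rolle} gives a system \eqref{eq:final} with $r=n+1$, with $\beta_{n+1}=2$ and with all $c_l\ne0$, which has at least $2m$ nondegenerate real solutions. By the inverse function theorem these are isolated among the complex solutions. The quantity $K$ of Theorem~\ref{thm:jacobians} equals $1+\sum_{i\le n}(\beta_i-1)+s\alpha$, so
\[
2m\le2\,\beta_1\cdots\beta_n\,(3K)^s\exp\bigl(s^2/L+2sL^{2L}\log L\bigr).
\]

(b) For all sufficiently large $s$, take $L=\lfloor\log s/(4\log\log s)\rfloor$. Then $2\le L\le\log s$, and hence
\[
L^{2L}\le\exp(2L\log\log s)\le\sqrt s .
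\]
We also have $K\le s(\alpha+\beta_1+\dots+\beta_n)$. Part (a) now gives
\[
Z\le\beta_1\cdots\beta_n\,(\alpha+\beta_1+\dots+\beta_n)^s\,
\exp\Bigl(\frac{s^2}{L}+2s^{3/2}\log\log s+s\log(3s)\Bigr),
\]
and the last exponent is $(4+o(1))\kappa(s)$. For the finitely many remaining $s\ge3$, take $L=2$ and enlarge $C$.

The assertion about \eqref{eq:system} follows from Example~\ref{ex:graph}. \qed

\begin{center}
\textbf{APPENDIX}
\end{center}

We first prove the two classical statements of Section~\ref{sec:prelim} in the forms used above, and then the three corollaries.

\paragraph{PROOF OF PROPOSITION~\ref{prop:rolle}.}
Replace each $M_l$ by its product with the new coordinate axis, keeping the notation. For $0\le l\le s$ consider the polynomial map
\[
\Phi_l=(F,J_1,\dots,J_l):\R^{n+1+s}\to\R^{n+1+l}.
\]
The tangent space of $M_l$ is the common kernel of the independent forms $\eta_{l+1},\dots,\eta_s$. By \eqref{eq:J}, a point of $M_l$ is a regular point of $\Phi_l|_{M_l}$ if and only if $J_{l+1}\ne0$ there.

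We show by induction that some value has at least $2m$ regular preimages under $\Phi_l|_{M_l}$. By the inverse function theorem, the same is then true of all values in a nonempty open set $\Omega_l$.

For $l=0$, choose $R$ larger than the norms of $m$ nondegenerate zeros. Each of them lifts to two points of the sphere $\|z\|=R$ at which the new coordinate is nonzero. These points are regular preimages of $(0,\dots,0,R^2)$.

Let $l\ge1$. By Sard's theorem, choose $b'\in\Omega_{l-1}$ which is a regular value of both $\Phi_{l-1}|_{M_{l-1}}$ and $\Phi_{l-1}|_{M_l}$. Then $\Gamma=M_l\cap\Phi_{l-1}^{-1}(b')$ is a smooth curve. It is closed and lies on a sphere, so it is a finite union of circles. Define a vector field $\tau$ by requiring, for every $1$-form $\zeta$,
\[
\zeta(\tau)\,dz=dF\wedge dJ_1\wedge\dots\wedge dJ_{l-1}\wedge\zeta\wedge\eta_{l+1}\wedge\dots\wedge\eta_s .
\]
Along $\Gamma$ this field is tangent to $\Gamma$ and nowhere zero, and $\eta_l(\tau)=J_l$.

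The zeros of $h_l$ on $\Gamma$ are the preimages of $b'$ in $M_{l-1}$. There are at least $2m$ of them, and $J_l\ne0$ at each one. By Definition~\ref{def:manifold}, $dh_l(\tau)$ has the sign of $J_l$ at these points. So the zeros are simple and finite in number, and $J_l$ has opposite signs at consecutive zeros on a circle.

The zeros cut the circles that contain them into as many arcs as there are zeros. If $|c|$ is small, then $J_l$ takes the value $c$ in the interior of each arc. Choose such a $c$ which is also a regular value of $J_l|_\Gamma$. Then $(b',c)$ has at least $2m$ regular preimages under $\Phi_l|_{M_l}$, which completes the induction.

Finally, $M_s$ is the whole space, and the open set $\Omega_s$ contains a point whose last $s$ coordinates are nonzero. \qed

\paragraph{PROOF OF LEMMA~\ref{lem:bezout}.}
Multiplying all the $\omega_j$ and $e_i$ by a common integer does not change the bound, so we may assume that they are integers. Choose $t_j\in\C$ different from the $j$th coordinate of each of the finitely many isolated zeros. Substitute $X_j=t_j+\xi_j^{\omega_j}$. The new polynomials have ordinary degrees at most $e_1,\dots,e_N$, and each isolated zero of the old system gives $\prod_j\omega_j$ isolated zeros of the new one. By B\'ezout's inequality \cite[Chapter 12]{Fu}, the new system has at most $\prod_ie_i$ isolated zeros in $\C^N$, whether or not its zero set has other components. \qed

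\paragraph{PROOF OF COROLLARY~\ref{cor:signs}.}
Choose one witness $\theta$ for each pattern that occurs. Let $\epsilon>0$ be smaller than every positive value taken by a $g_j$ at a witness. By Sard's theorem there are thresholds $0<t_j^0<t_j^1<\epsilon$ with the following property. For each $S\subset\{1,\dots,m\}$ and $\chi\in\{0,1\}^S$, the vector $(t_j^{\chi_j})_{j\in S}$ is a regular value of $(g_j)_{j\in S}$. The corresponding level set $V_{S,\chi}$ is a manifold of codimension $|S|$, and it is empty if $|S|>W$.

Using Sard's theorem again, choose $\theta_0\in\R^W$ which is a regular value of all the maps
\[
V_{S,\chi}\times\R^S\to\R^W,\qquad(\theta,\xi)\mapsto\theta-\sum_{j\in S}\xi_j\nabla g_j(\theta).
\]
Then every solution $(\theta,\xi)$ of the square system
\begin{equation}\label{eq:lagrange}
g_j(\theta)=t_j^{\chi_j}\quad(j\in S),\qquad \theta-\theta_0=\sum_{j\in S}\xi_j\nabla g_j(\theta)
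\end{equation}
is nondegenerate.

To a pattern that occurs, associate the set on which $g_j\ge t_j^1$ at the positions labeled $1$ and $g_j\le t_j^0$ at the positions labeled $0$. These sets are closed, nonempty and pairwise disjoint. In each of them take a point nearest to $\theta_0$, and let $S$ index the constraints that are active there. This point is a local minimizer of $\|\theta-\theta_0\|^2$ on some $V_{S,\chi}$, so it extends to a solution of \eqref{eq:lagrange}. Distinct patterns give distinct points.

There are at most $(2m+1)^W$ pairs $(S,\chi)$ with $|S|\le W$. For each of them, \eqref{eq:lagrange} is a Pfaffian system in at most $2W$ variables, with equations of degree at most $\alpha+\beta$. Its chain is the concatenation of the chains of the $g_j$, $j\in S$, padded with zero functions to length $WU$. By Theorem~\ref{thm:main}(b), its number of solutions is at most
\[
e^{C\kappa(WU)}(\alpha+\beta)^{2W}\bigl(\alpha+2W(\alpha+\beta)\bigr)^{WU}
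\le e^{C\kappa(WU)}\bigl(3W(\alpha+\beta)\bigr)^{3WU}.
\]
Summing over the pairs $(S,\chi)$ completes the proof. \qed

\paragraph{PROOF OF COROLLARY~\ref{cor:vc}.}
Fix an input. As functions of the parameter $\theta\in\R^W$, the outputs of the units have the form $f_j=\sigma\bigl(q_j(\theta,f_1,\dots,f_{j-1})\bigr)$, where $q_j(\theta,y)$ is a polynomial of degree at most $2$. Since $\sigma'=\sigma(1-\sigma)$,
\[
\frac{\partial f_j}{\partial\theta_i}=f_j(1-f_j)\Bigl(\frac{\partial q_j}{\partial\theta_i}+\sum_{p<j}\frac{\partial q_j}{\partial y_p}\,\frac{\partial f_p}{\partial\theta_i}\Bigr).
\]
By induction, the right-hand side is a polynomial of degree at most $3j$ in $\theta,f_1,\dots,f_j$. The final affine combination is therefore a Pfaffian function of format $(U,3U,2)$.

Suppose that all labelings of $m$ inputs are realized. Since $WU\log(WU)=O(\kappa(WU))$, Corollary~\ref{cor:signs} gives
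\[
m\log2\le W\log(2m+1)+C\kappa(WU).
\]
One of the two terms on the right is at least half of the left-hand side. Hence $m=O(W\log(2W))$ or $m=O(\kappa(WU))$, and in both cases $m=O(\kappa(WU))$. \qed

\paragraph{PROOF OF COROLLARY~\ref{cor:mixtures}.}
Each partial derivative of a Gaussian density is the product of that density and an affine function. So the $k$ densities form a chain with $\alpha=2$, and the critical point equations form a system \eqref{eq:system} with $n=d$ and $\beta_1=\dots=\beta_d=2$. Theorem~\ref{thm:main}(b) gives the stated bound. \qed

\end{document}
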